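\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\pf{\noindent{\it Proof. }}
\def\qed{\hfill$\blacksquare$\medskip}
\def\C{{\mathcal C}}
\def\D{{\mathcal D}}
\def\Z{{\mathbf Z}}
\def\one{{\mathbf 1}}
\def\o{\otimes}
\def\e{\varepsilon}
\def\Hom{{\rm Hom}}
\def\End{{\rm End}}
\def\Tr{{\rm Tr}}
\def\Br{{\rm Br}}
\def\Gr{{\rm Gr}}
\def\FP{{\rm FPdim}}
\def\id{{\rm id}}
\def\la{\langle}
\def\ra{\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{Tensor Categories of Prime Dimension\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\C$ be a finite tensor category of prime Frobenius--Perron dimension $p$
over an algebraically closed field of any characteristic. We prove that every
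simple object of $\C$ is invertible. This settles a conjecture which was known
in characteristic 0 and open in positive characteristic. The main step is an
exact formula for the Brauer trace of a natural twist operator.
\end{abstract}

\section{Introduction}
Let $p$ be a prime and $k$ an algebraically closed field of characteristic
$q\ge 0$. For $q=0$, every Hopf algebra of dimension $p$ is a group algebra
\cite{Zhu}, and every fusion category of Frobenius--Perron dimension $p$ is
{\em pointed}, which means that its simple objects are invertible \cite{ENO05}.
It is conjectured that all finite tensor categories of dimension $p$ are
pointed, whatever the value of $q$ \cite[Section 7]{Et}. Etingof, Gelaki,
Nikshych and Ostrik have recently proved this for $q=0$ \cite{EGNO26}. For
$q>0$ the conjecture is known when $p\le 31$ or when there are few simple
objects \cite{Et}. For Hopf algebras it is also known when $q=p$, $q=2$ or
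$p<4q$ \cite{NW}, and the last bound was improved in \cite{Et}. To our
knowledge, the case $q>0$ has remained open even for fusion categories, as the
lifting theorem of \cite{ENO05} requires a non-zero global dimension. In this
paper we prove the conjecture for all $p$ and $q$ (Theorem \ref{main}).\\

Our model is Ng's classification of the Hopf algebras of dimension $p^2$
\cite{Ng}. There a trace formula and the irreducibility of a cyclotomic
polynomial force eigenspaces attached to the antipode to have equal dimensions,
and the algebra is so small that only an extreme case survives. A tensor
category has no antipode, and we use instead a twist operator $\theta$ on
spaces $T(V,M)$. The more serious obstacle is that a trace in characteristic
$q$ sees multiplicities only modulo $q$. We overcome it by computing the
{\em Brauer} trace of $\theta$ exactly (Theorem \ref{trace}). For this we lift
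a single matrix to the Witt vectors. The category itself is never lifted.\\

Section \ref{s2} collects the background and three lemmas of linear algebra.
We define the twist in Section \ref{s3}, and we bound the orders and the number
of its eigenvalues in Section \ref{s4}. The trace formula is obtained in
Section \ref{s5}. In Section \ref{s6} we treat the cases $q\neq p$ and $q=p$ in
turn and deduce the main theorem.

\section{Notation and Preliminaries}\label{s2}
We follow \cite{EGNO} for tensor categories and suppress associativity
constraints. Let $H$ be a quasi-Hopf algebra of finite dimension $d$ over $k$,
and let $\C$ be the category of its finite-dimensional left modules. An
unadorned $\o$ between modules is the tensor product of $\C$. The letter $L$
runs over the simple objects, $r$ is their number, and $P(L)$ and $I(L)$ denote
the projective cover and the injective hull.

Projective and injective objects coincide, and they form a tensor ideal
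\cite[Section 6.1]{EGNO}. We have
\begin{equation}\label{reg}
H\cong\bigoplus_L P(L)^{\oplus\dim L}\cong\bigoplus_L I(L)^{\oplus\dim L},
\end{equation}
and there are isomorphisms with a free module, natural in $U\in\C$,
\begin{equation}\label{free}
U\o H\cong H\o_k U\cong H\o U .
\end{equation}
We write $\lambda(U)$ and $\varrho(U)$ for left and right multiplication by
$[U]$ on the Grothendieck ring $\Gr(\C)$. Their eigenvalues have absolute value
at most $\dim U=\FP(U)$.

\begin{thm}{\rm \cite[Section 6.3]{EGNO}}\label{NZ}
If $\D$ is a tensor subcategory of $\C$, then the integer $\FP(\D)$ divides
$d$, and it equals $d$ only if $\D=\C$.
\end{thm}

\begin{thm}{\rm \cite{ENO04}}\label{S4}
If $\one$ is the only invertible object of $\C$, then there is an isomorphism
of tensor functors $\delta_U:U\to U^{****}$.
\end{thm}

For an $H$-bimodule $Z$ put $\la Z\ra=Z/[H,Z]$. If $Z$ is a projective
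bimodule, then
\begin{equation}\label{hh}
\dim\la Z\ra=\sum_L\,[Z\o_H L:L].
\end{equation}
Indeed, both sides equal $\dim fHe$ when $Z=He\o_k fH$ for idempotents $e,f$.\\

{\em From now on, until Theorem \ref{main}, we assume that $q>0$ and
$k=\overline{\mathbf F}_q$.} Let $W$ be the ring of Witt vectors of $k$ and
$\omega:k\to W$ the Teichm\"uller map. The {\em Brauer trace} $\Br(A)\in W$ of
an operator $A$ over $k$ is the sum of $\omega(\xi)$ over the eigenvalues $\xi$
of $A$. Multiplicities of eigenvalues are always algebraic multiplicities.

The first lemma is a variant of the equidistribution argument in
\cite[Lemma 2.6]{AS} and \cite{Ng}.

\begin{lem}\label{equi}
Let $p\ne q$ be a prime and $A$ an invertible operator whose eigenvalues have
$p$-power order and are not all $1$. If $\Br(A)$ is a non-negative integer,
then $A$ has at least $p$ distinct eigenvalues.
\end{lem}
\pf Let $\xi$ be an eigenvalue of largest order $p^a$, and let $m_i$ be the
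multiplicity of $\xi^i$ for $0\le i<p^a$. Then $\omega(\xi)$ is a root of the
integral polynomial $\sum m_it^i-\Br(A)$. This polynomial is therefore divisible
by $\sum_{j=0}^{p-1}t^{jp^{a-1}}$, and its coefficients depend only on $i$
modulo $p^{a-1}$. Since $\Br(A)\ge0$, we get $m_i\ge m_1>0$ for all $p$ indices
$i\equiv1\pmod{p^{a-1}}$. \qed

Our use of the next lemma is similar in spirit to the arguments with
prime-power rotations for Hattori--Stallings ranks in \cite{Bass}.

\begin{lem}\label{orbit}
Let $F\subset k$ be a finite field, $s\ne q$ a prime, and $\xi\in F^\times$ an
element of order divisible by $s$. There is a constant $c$ such that, for all
$b\ge c$ and all square matrices $A$ over $F$, the multiplicity of $\xi$ as an
eigenvalue of $A^{s^b}$ is divisible by $s^{b-c}$.
\end{lem}
\pf Let $c=v_s(|F|^{2(s-1)}-1)$. The eigenvalues $\eta$ of $A$ with
$\eta^{s^b}=\xi$ are permuted by the Galois group of $F$, which preserves their
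multiplicities. The order of such an $\eta$ is divisible by $s^{b+1}$. If its
orbit has length $n$, then $\eta^{|F|^n-1}=1$, and so
$$
b+1\le v_s(|F|^{2(s-1)n}-1)=c+v_s(n).
$$
Thus every orbit has length divisible by $s^{b-c}$. \qed

For an integer $a$ prime to $q$, define
\begin{equation}\label{gi}
g_i(t)=t^{i!}\bigl(1-(t-a)^{i!}\bigr)\in t\Z[t].
\end{equation}

\begin{lem}\label{witt}
Let $\tilde A$ be a square matrix over $W$ with reduction $A$, and let $N=q^n$
with $n\ge1$.
\begin{enumerate}
\item[\rm(i)] $\Tr(\tilde A^N)\equiv\Br(A^N)\pmod{qN}$.
\item[\rm(ii)] The sequence $g_i(\tilde A)$ converges to an idempotent, whose
reduction is the projection onto the generalized $a$-eigenspace of $A$.
\item[\rm(iii)] Let $\rho$ generate a cyclic group of order $N$ permuting a
basis of a free $W$-module of finite rank. For a matrix $B$ commuting with
$\rho$, let $\beta(B)$ be the reduction of its submatrix indexed by the fixed
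basis vectors. Then $\beta$ is a homomorphism of $W$-algebras, and
$\Tr(\rho e)={\rm rank}\,\beta(e)$ for every idempotent $e$ commuting with
$\rho$.
\end{enumerate}
\end{lem}
\pf (i) Expand $\Tr((\tilde A+qB)^N)$ and collect the words into orbits under
rotation. A word that involves $qB$ and has an orbit of length $q^m$ contains
$qB$ at least $q^{n-m}\ge n-m+1$ times. Its orbit therefore contributes a
multiple of $q^{n+1}$. So the lift is irrelevant modulo $qN$, and after a change
of basis we can take it triangular with Teichm\"uller diagonal entries.

(ii) Modulo any power of $q$, the matrices $\tilde A$ and $\tilde A-a$ lie in a
finite ring. Hence their $i!$-th powers converge to commuting idempotents.
Modulo $q$, these kill exactly the generalized eigenspaces of $A$ for $0$ and
for $a$, respectively.

(iii) The matrix $\beta(B)$ is the map induced by $B$ on the Brauer quotient
\cite{Br}. This quotient is an additive functor, and on a permutation module it
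has the fixed basis vectors as a basis. Transitive permutation modules of a
$q$-group over $W$ are indecomposable. So the image of $e$ is a permutation
module by the Krull--Schmidt theorem, and both sides count its fixed basis
vectors. \qed

\section{The twist of a pair of modules}\label{s3}
For $V,M\in\C$ consider the coend
$$
T(V,M)=\int^{U\in\C}\Hom(U,V\o U\o M).
$$
It is spanned by symbols $[U,f]$, linear in $f:U\to V\o U\o M$, subject to
\begin{equation}\label{rel}
[U,(1\o u\o1)f]=[U',fu]\qquad(u:U'\to U,\ \ f:U\to V\o U'\o M).
\end{equation}
It is an additive functor of $V$ and of $M$. Define
$$
R_{M,M'}:T(V,M\o M')\to T(V,M'\o M),\qquad [U,f]\mapsto[U\o M,f\o1_M].
$$
We call $\theta=\theta_M=R_{M,\one}$ the {\em twist} of $T(V,M)$. It is clearly
natural in $V$. It is also natural in $M$: for $h:M\to M'$, both $h_*\theta$ and
$\theta h_*$ send $[U,f]$ to $[U\o M,f\o h]$, by (\ref{rel}). Moreover,
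$\theta_{M\o M'}=R_{M',M}R_{M,M'}$, so $R_{M,M'}$ intertwines the twists.
On $T(V,M^{\o j})$ we have $\theta=R^j$, where $R=R_{M,M^{\o(j-1)}}$.

\begin{example}\label{ex}{\rm
(i) The twist of $T(\one,M)$ is the identity. This follows from (\ref{rel}),
applied to a morphism $u:U\to U\o M$ and the identity of $U\o M$.

(ii) In the category of $\Z_p$-graded vector spaces, let $g\ne\one$ be simple.
Then $T(g,g^{-1})$ has a basis indexed by $\Z_p$, which $\theta$ permutes
cyclically.}
\end{example}

The exact functors $V\o-$ and $-\o M$ are given by the bimodules $X_V=V\o H$ and
$Y_M=H\o M$. By (\ref{free}), $X_H$ and $Y_H$ are free bimodules of rank one.

\begin{lem}\label{bimod}
Let $M$ be projective. Then $T(V,M)\cong\la X_V\o_HY_M\ra$, the twist is
invertible, and
\begin{equation}\label{dimT}
\dim T(V,M)=\sum_L\,[V\o L\o M:L]=\Tr\bigl(\lambda(V)\varrho(M)\bigr).
\end{equation}
In particular, $T(V,H)\cong V\o H$ is exact in $V$ and has dimension $d\dim V$.
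Let $\phi:Y_M\o_HX_V\to X_V\o_HY_M$ be given by associativity. Then $R$ acts on
$T(V,M^{\o j})\cong\la X_V\o_HY_M\o_H\dots\o_HY_M\ra$ by
\begin{equation}\label{R}
x\o y_1\o\dots\o y_j\ \mapsto\ \phi(y_j\o x)\o y_1\o\dots\o y_{j-1}.
\end{equation}
\end{lem}
\pf The functor $\Phi=V\o-\o M$ is exact and takes projective values, so
$\Hom(U,\Phi(-))$ is exact. Hence
$\Hom(U,\Phi U')\cong\Hom(U,\Phi H)\o_HU'$. Taking the coend and applying
Yoneda's lemma gives $T(V,M)\cong\la\Phi H\ra$. Here $z\in\Phi H$ corresponds to
$[H,f]$ with $f(1)=z$. The bimodule $X_V\o_HY_H\cong X_V\o_kH$ is projective,
because $X_V$ is a projective left module. So (\ref{dimT}) follows from
(\ref{hh}).

For (\ref{R}), write the given element as $z\o y_j$ with $z$ in a bimodule $Z$.
Let $u:H\to Y_M$ and $w:H\to Z$ send $1$ to $y_j$ and to $z$. The corresponding
morphism is $f=(1_Z\o u)w$, and $R$ applies the functor $Y_M\o_H-$ to it.
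Relation (\ref{rel}) for $u$ turns the result into the class of $y_j\o z$, which
is then reassociated by $\phi$. The map (\ref{R}) is invertible, and hence so is
$\theta$. \qed

We now describe the twist for all powers of $M$ by a single matrix. Below,
$G_{0i}$ means $G$ acting on $X_V$ and on the $i$th copy of $H$.

\begin{lem}\label{gate}
Let $M$ be a direct summand of $H$. There is a linear operator $G$ on
$X_V\o_kH$, natural in $V$, with the following properties.
\begin{enumerate}
\item[\rm(i)] For $j\ge1$, the eigenvalues of $\theta$ on $T(V,M^{\o j})$ are the
non-zero eigenvalues of $G_{01}\cdots G_{0j}$ on $X_V\o_kH^{\o_kj}$, with the
same multiplicities.
\item[\rm(ii)] The partial trace $D=(\id\o\Tr)(G)\in\End_k(X_V)$ vanishes on
$[H,X_V]$.
\item[\rm(iii)] If $M=H$, the operators $R$ on the spaces $T(V,H^{\o j})$ have
matrices over one finite field, independent of $j$.
\end{enumerate}
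\end{lem}
\pf Put $X=X_V$, and let $\eta$ be a free generator of the bimodule $Y=Y_H$.
Extend $\phi$ to $Y\o_HX\to X\o_HY=X\eta H\cong X\o_kH$ by zero on the summand
coming from a complement of $M$. Then (\ref{R}) defines an operator $R$ on
$\la X\o_HY\o_H\dots\o_HY\ra$, and $R^j$ is the direct sum of $\theta$ and zero.

Identify this space with $X\o_kH^{\o_k(j-1)}$, letting $(x;h_1,\dots,h_{j-1})$
stand for $x\eta h_1\eta\cdots h_{j-1}\eta$. Write
$\phi(\eta\o x)=\sum x'\o h'$ and set
\begin{align*}
\iota(x;h_1,\dots,h_{j-1})&=\sum(x';h',h_1,\dots,h_{j-1}),\\
\pi(x;h_1,\dots,h_j)&=(h_jx;h_1,\dots,h_{j-1}).
\end{align*}
Then $R=\pi\iota$, which proves (iii).

Define $G(x\o h)=\phi(\eta\o hx)$. The operator $\iota\pi$ applies $G_{0j}$ and
then moves the last copy of $H$ to the first place. Hence
$(\iota\pi)^j=G_{01}\cdots G_{0j}$. This operator has the same non-zero
eigenvalues as $(\pi\iota)^j$, which proves (i).

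Finally, let $m_b$ be right multiplication by $b\in H$. Then
$$
G(xb\o h)=(1\o m_b)G(x\o h),\qquad G(bx\o h)=G(1\o m_b)(x\o h).
$$
Taking the trace over $H$ gives $D(xb)=D(bx)$. \qed

\section{Eigenvalues of the twist}\label{s4}

\begin{prop}\label{order}
Let $M$ be projective and $\xi$ an eigenvalue of $\theta$ on $T(V,M)$. Then every
prime factor of the order of $\xi$ divides $d$ and is different from $q$.
\end{prop}
\pf We may assume $M=H$. Let $m>0$ be the multiplicity of $\xi$, and let $s$ be a
prime factor of its order. Clearly $s\ne q$. Put $j=s^b$. Since $H^{\o j}$ is free
of rank $d^{j-1}$, the eigenvalue $\xi$ of $\theta=R^j$ on $T(V,H^{\o j})$ has
multiplicity $d^{j-1}m$. By Lemmas \ref{gate}(iii) and \ref{orbit}, this number is
divisible by $s^{b-c}$, with $c$ independent of $b$. Taking $b$ large, we obtain
$s\mid d$. \qed

\begin{lem}\label{gen}
Let $V$ be simple and $M$ projective. Every eigenvalue of $\theta$ on $T(V,M)$ is
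an eigenvalue of $\theta$ on $T(V,I(V^*))$.
\end{lem}
\pf It suffices to show that each symbol $[U,f]\in T(V,M)$ lies in the image of a
map $T(V,I(V^*))\to T(V,M)$ which intertwines the twists. Put $M'=U\o M\o U^*$ and
$$
g=(f\o1_{U^*})\,{\rm coev}_U:\one\to V\o M'.
$$
The map $R_{U,M\o U^*}$ sends $[\one,g]\in T(V,M')$ to $[U,g\o1_U]$. The map
induced by $1_M\o{\rm ev}_U$ sends this to $[U,f]$.

Next, $g=(1_V\o g')\,{\rm coev}_V$ for some $g':V^*\to M'$. As $M'$ is injective,
$g'$ extends to a morphism $h:I(V^*)\to M'$. Thus $[\one,g]$ lies in the image of
$h_*$. All three maps intertwine the twists. \qed

\begin{prop}\label{extreme}
Let $V$ be simple, and suppose that $\theta$ has at least $d$ distinct eigenvalues
on $T(V,H)$. Then $V^{**}\cong V$, and all composition factors of $V\o V^*\o V^*$
are isomorphic to $V^*$.
\end{prop}
\pf By Lemma \ref{gen}, $\dim T(V,I(V^*))\ge d$. By (\ref{reg}),
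$$
d\dim V=\dim T(V,H)=\sum_{L'}\dim L'\cdot\dim T(V,I(L')),
$$
and the term $L'=V^*$ already accounts for the left side. So $T(V,I(L'))=0$ for
every simple $L'\not\cong V^*$. For such $L'$ and any simple $L$, equation
(\ref{dimT}) gives
$$
0=\dim\Hom(P(L),V\o L\o I(L'))=[L^*\o V^*\o P(L):L'].
$$
Take $L={}^*V$. We find that $V^*$ is the only composition factor of
$V\o V^*\o{}^*V$. This object contains ${}^*V$, so ${}^*V\cong V^*$. Both claims
follow. \qed

\section{Arithmetic properties of the twist}\label{s5}
For projective $M$, let $\tau(V,M)$ be the Brauer trace of $\theta$ on $T(V,M)$.
For $g=\sum_{j\ge1}c_jt^j\in t\Z[t]$, put
$$
\tau(V,g(M))=\sum_jc_j\,\tau(V,M^{\o j}).
$$
The proof below computes one trace in two directions. Such an interchange
underlies the indicator formulas of \cite{KSZ} and the secondary traces of
\cite{BN}. Here we perform it on a lift of the matrix $G$. It is a formal
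identity, so the lift need not satisfy any equation.

\begin{thm}\label{trace}
Let $M$ be a direct summand of $H$ whose dimension $a$ is prime to $q$. Let
$\nu_M(V)$ be the multiplicity of $a$ as an eigenvalue of the operator induced by
$D$ on $\la X_V\ra$. With $g_i$ as in {\rm(\ref{gi})}, we have
$$
\lim_{i\to\infty}\tau(V,g_i(M))=\nu_M(V)\qquad\mbox{in }W .
$$
\end{thm}
\pf Fix bases of $X_V$ and $H$. Choose $N=q^n$ so that ${\mathbf F}_N$ contains the
entries of $G$ and the eigenvalues of $\theta$ on $T(V,H)$. There are arbitrarily
large such $N$. The eigenvalues of $\theta$ on every $T(V,M^{\o j})$ then lie in
${\mathbf F}_N$ as well.

Lift $G$ to a matrix $\tilde G=\sum_\alpha A_\alpha\o B_\alpha$ over $W$, where the
$A_\alpha$ act on a free module $\tilde X$ lifting $X_V$. On $\tilde X^{\o N}$ define
$$
\tilde D=\sum_{\alpha_1,\dots,\alpha_N}\Tr(B_{\alpha_1}\cdots B_{\alpha_N})\,
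A_{\alpha_1}\o\dots\o A_{\alpha_N}.
$$
Let $\rho$ be the cyclic shift of the factors, in the direction for which
$\Tr(\rho\,(A_1\o\dots\o A_N))=\Tr(A_1\cdots A_N)$. It commutes with $\tilde D$.
For $j\ge1$ we have
\begin{equation}\label{swap}
\Tr\bigl((\tilde G_{01}\cdots\tilde G_{0j})^N\bigr)=\Tr(\rho\tilde D^j),
\end{equation}
since both sides are the sum, over all $N\times j$ arrays $(\alpha_{uv})$, of
$$
\Tr\Bigl(\prod_{u=1}^N\prod_{v=1}^jA_{\alpha_{uv}}\Bigr)\,
\prod_{v=1}^j\Tr\Bigl(\prod_{u=1}^NB_{\alpha_{uv}}\Bigr).
$$
By Lemmas \ref{witt}(i) and \ref{gate}(i) and the choice of $N$, the left side of
(\ref{swap}) is congruent to $\tau(V,M^{\o j})$ modulo $qN$. Let
$e=\lim g_i(\tilde D)$. Then, for all large $i$,
$$
\tau(V,g_i(M))\equiv\Tr(\rho\,g_i(\tilde D))\equiv\Tr(\rho e)\pmod{qN}.
$$

We compute $\Tr(\rho e)$ by Lemma \ref{witt}(iii). The basis vectors fixed by
$\rho$ are the $x^{\o N}$, with $x$ in the basis of $\tilde X$. View $G$ as a
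matrix with entries $G^{xy}\in\End_k(H)$. The $(x,y)$-entry of $\beta(\tilde D)$ is
$$
\Tr\bigl((G^{xy})^N\bigr)=\Tr(G^{xy})^N=\Tr(G^{xy}).
$$
So $\beta(\tilde D)=D$, and $\beta(e)$ is the projection onto the generalized
$a$-eigenspace of $D$. Since $a\ne0$ in $k$, its rank is $\nu_M(V)$ by Lemma
\ref{gate}(ii). Hence $\Tr(\rho e)=\nu_M(V)$, and the theorem follows as $N$ is
arbitrarily large. \qed

\begin{cor}\label{int}
If $q\nmid d$, then $\tau(V,H)=d\,\nu_H(V)$, where $\nu_H(V)$ is an integer with
$0\le\nu_H(V)\le\dim\la X_V\ra$.
\end{cor}
\pf We have $\tau(V,H^{\o j})=d^{j-1}\tau(V,H)$. Therefore
$\tau(V,g_i(H))=g_i(d)\,\tau(V,H)/d$, and $g_i(d)=d^{\,i!}$ tends to $1$. \qed

\section{Tensor categories of dimension $p$}\label{s6}
If $d=p$ is prime and $\C$ has an invertible object $V\not\cong\one$, then $V$
generates $\C$ by Theorem \ref{NZ}, and so $\C$ is pointed. We use this in both
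of the cases $q\ne p$ and $q=p$.

\begin{prop}\label{coprime}
If $d=p$ is a prime different from $q$, then $\C$ is pointed.
\end{prop}
\pf {\em Case (a): $\theta$ is not unipotent on $T(V,H)$ for some simple $V$.}
Then $V\not\cong\one$ by Example \ref{ex}(i). The eigenvalues have $p$-power order
by Proposition \ref{order}, and the Brauer trace is a non-negative integer by
Corollary \ref{int}. So there are at least $p$ distinct eigenvalues by Lemma
\ref{equi}, and Proposition \ref{extreme} applies.

In particular, $V\o V^*$ is self-dual. The subquotients of direct sums of its
tensor powers form a tensor subcategory $\D$. For $U\in\D$, all composition factors
of $U\o V^*$ are isomorphic to $V^*$. It follows that $V\notin\D$, because $V\o V^*$
contains $\one$. By Theorem \ref{NZ}, $\FP(\D)=1$. So $V\o V^*$ is a direct sum of
copies of $\one$, and there is only one copy since $V$ is simple. Hence $V$ is
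invertible and $\C$ is pointed.

{\em Case (b): $\theta$ is unipotent on $T(V,H)$ for every simple $V$.} By exactness
it is unipotent for all $V$, so $\tau(V,H)=p\dim V$. If $P$ is projective, then
$X_P$ is a projective bimodule. Corollary \ref{int} and (\ref{hh}) give
$$
\dim P=\nu_H(P)\le\dim\la X_P\ra=\Tr\,\lambda(P).
$$
For $P=H$ both ends equal $p$. By (\ref{reg}), equality then holds for every
indecomposable projective, and hence for every projective.

Apply this to the tensor powers of $P=P(\one)$. We see that $\lambda(P)$ has the
simple eigenvalue $\dim P$, with eigenvector $[H]$, and that its other eigenvalues
are $0$. Thus, for large $n$,
$$
[P]^n=\frac{(\dim P)^n}{p}\,[H].
$$
By (\ref{reg}), $[H:\one]=\dim\Hom(P,H)=\dim P$. Comparing coefficients of $[\one]$
shows that $p\mid\dim P$. Hence $H\cong P(\one)$, and $\one$ is the only simple
object. \qed

The Cartan matrix of a non-semisimple $\C$ is singular over $k$ whenever the double
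dual functor is isomorphic to the identity \cite[Theorem 6.6.1]{EGNO}. We need this
conclusion under other hypotheses. A related criterion for pivotality in odd
dimension is given in \cite{EGNO26}.

\begin{lem}\label{cartan}
Suppose that $q$ and $d$ are odd, that $\one$ is the only invertible object of $\C$,
and that $\C$ is not semisimple. Then the Cartan matrix of $\C$ is singular over $k$.
\end{lem}
\pf By Theorem \ref{S4}, the double dual defines an action of the group of order 2
on $\C$. Let $\tilde\C$ be the equivariantization. Its objects are the pairs $(U,u)$
with $u:U\to U^{**}$ and $u^{**}u=\delta_U$. Put $\e=(\one,-1)$.

Call a simple object $L$ of $\C$ {\em fixed} if $L\cong L^{**}$. Since $q\neq 2$, a
fixed $L$ has two lifts $L'$ and $L'\o\e$, whose projective covers lift $P(L)$. We
take $\one'=\one$. The other simple objects of $\tilde\C$ lift the sums
$L\oplus L^{**}$ and are stable under $\e$. By (\ref{reg}), $H$ lifts to a projective
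object $\tilde H=(H,u)$.

For fixed $L$ and projective $P\in\tilde\C$, put
$$
t_L(P)=\dim\Hom(P,L')-\dim\Hom(P,L'\o\e),\qquad t=t_{\one}.
$$
Let $K$ be the Grothendieck ring of projective objects of $\tilde\C$, modulo the
ideal of elements fixed by $\e$, with scalars extended to the 2-adic integers
$\widehat\Z_2$. It is a $\Gr(\tilde\C)$-module on which $\e$ acts as $-1$. The classes
$[P(L')]$ form a basis of $K$, with coordinate functions $t_L$. Let $v\in K$ be the
class of $\tilde H$.\\

{\em Step 1.} Modulo 2, $t_L(P)$ is the dimension of $\Hom_\C(P,L)$. So (\ref{free})
gives $[U]v\equiv(\dim U)v\pmod2$ for $U\in\tilde\C$, and $v\not\equiv0\pmod 2$. In
particular $v^2\equiv v$, and the powers $v^{2^b}$ converge to an idempotent
$e\equiv v$. The direct summand $Ke$ of $K$ has rank one modulo 2, so
$Ke=\widehat\Z_2e$. Therefore $xe=\chi(x)e$ for a ring homomorphism
$\chi:\Gr(\tilde\C)\to\widehat\Z_2$ with $\chi(\e)=-1$. By adjunction,
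$t_L(e)=t([L'^*]e)=\chi(L'^*)\,t(e)$. Expanding the first factor of $e^2=e$ in the
basis, we get
\begin{equation}\label{codeg}
1=t(e)\sum_{L\ {\rm fixed}}\chi(L'^*)\,\chi(P(L')).
\end{equation}

{\em Step 2.} We claim that $t(e)=1/d$. Let $n=2^b$. The space
$\Hom_\C(H^{\o n},\one)$ has dimension $d^{n-1}$. It carries the involution
$\sigma(f)=f^{**}\circ u^{\o n}$, and $t(v^n)$ is the difference of the multiplicities
of $1$ and $-1$ for $\sigma$.

Composing the duality isomorphism
$\Hom(H^{\o(n-1)}\o H,\one)\cong\Hom(H^{**}\o H^{\o(n-1)},\one)$ with $u$ gives a
rotation operator $E$ with $E^n=\sigma$; compare \cite{NS}. These operators are defined
over any finite field containing the structure constants of $H$ and the entries of $u$.
By Lemma \ref{orbit}, the multiplicity of $-1$ is divisible by $2^{b-c}$. Hence
$t(e)=\lim d^{\,2^b-1}=1/d$.\\

{\em Step 3.} The values of $\chi$ are algebraic, and we embed the field they generate
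in $\mathbf C$. For $U\in\tilde\C$, the number $\chi(U)$ is an eigenvalue of
multiplication by $[U]$, so $|\chi(U)|\le\dim U$. By (\ref{codeg}), Step 2 and
(\ref{reg}),
$$
\sum_{L\ {\rm fixed}}\chi(L'^*)\,\chi(P(L'))=d=\sum_L\dim L\cdot\dim P(L).
$$
Thus every $L$ is fixed and $|\chi(P(L'))|=\dim P(L)$. Consequently $\chi(U)/\dim U$
takes one and the same value, of modulus 1, on all composition factors $U$ of $P(L')$.

Since $\chi(\e)=-1$, we can choose the lifts $L'$ so that every $\chi(L')$ has argument
in $[0,\pi)$. This retains $\one'=\one$. All composition factors of each $P(L')$ are
then among the chosen lifts.

The categorical trace of $u$ defines an additive function $(U,u)\mapsto\Tr(u)\in k$ on
$\tilde\C$ \cite[Section 4.7]{EGNO}, with value 1 on $\one$. It vanishes on a projective
$P$, for otherwise $\one$ would be a direct summand of the projective object $P\o P^*$.
Its values on the chosen lifts therefore form a non-zero null vector of the Cartan
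matrix of $\C$. \qed

\begin{prop}\label{defining}
If $d=q=p$ is an odd prime, then $\C$ is pointed.
\end{prop}
\pf Suppose not. Then $\one$ is the only invertible object and $r>1$. Let $M$ be an
indecomposable projective. By (\ref{reg}), $a=\dim M<p$. All twists are unipotent by
Proposition \ref{order}. So Theorem \ref{trace} and (\ref{dimT}) give
\begin{equation}\label{nu}
\nu_M(V)=\lim_i\Tr\bigl(\lambda(V)\,g_i(\varrho(M))\bigr).
\end{equation}
For $V=H$, the right side is $\lim p\,g_i(a)=p=\dim\la X_H\ra$. So $a$ is the only
eigenvalue of $D$ on $\la X_H\ra$. The counit induces a surjection
$\la X_H\ra\to\la X_{\one}\ra=H/[H,H]$ which commutes with $D$. Hence
$$
\nu_M(\one)=\dim H/[H,H]\ge r .
$$
By (\ref{nu}) and Lemma \ref{witt}(ii), $\nu_M(\one)$ is also the multiplicity of $a$
as an eigenvalue of the $r\times r$ matrix $\varrho(M)$ modulo $p$. We conclude that
\begin{equation}\label{local}
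\dim M\mbox{ is the only eigenvalue of }\varrho(M)\mbox{ modulo }p .
\end{equation}
In particular, $[M]$ is a unit of $\Gr(\C)\o k$. The classes of projectives span an
ideal of this algebra, so they span all of it. Thus the Cartan matrix is non-singular
over $k$, and $\C$ is semisimple by Lemma \ref{cartan}.

Now (\ref{local}) holds for every simple $M$. Let $\kappa=\sum_L[L^*][L]$. The
coefficient of $[M]$ in $\kappa$ is $\Tr\,\varrho(M)\equiv r\dim M$, so
$\kappa\equiv r[H]\pmod p$. Hence $\lambda(\kappa)$ is divisible by $p$ on the lattice
$\Gr(\C)/\Z[H]$, which has rank $r-1$. Also $\kappa[H]=p[H]$. It follows that $p^r$
divides $\det\lambda(\kappa)$.

On the other hand, $\lambda(\kappa)=\sum_L\lambda(L)^t\lambda(L)$ is symmetric and
positive definite, and its eigenvalues are at most $\FP(\kappa)=p$. So all of them equal
$p$, and $\kappa=p[\one]$. The coefficient of $[\one]$ gives $r=p=\sum_L(\dim L)^2$.
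Thus every simple object has dimension 1, a contradiction. \qed

We now drop all assumptions on the field and on the existence of $H$.

\begin{thm}\label{main}
Let $\C$ be a finite tensor category of prime Frobenius--Perron dimension $p$ over an
algebraically closed field $k$ of any characteristic. Then $\C$ is pointed. More
precisely, one of the following holds:
\begin{enumerate}
\item[\rm(a)] $\C$ is equivalent to ${\rm Vec}_{\Z_p}^{\alpha}$ for some
$\alpha\in H^3(\Z_p,k^\times)$;
\item[\rm(b)] $k$ has characteristic $p$, and $\one$ is the only simple object of $\C$.
\end{enumerate}
\end{thm}
\pf Recall that $p=\sum_L\FP(L)\,\FP(P(L))$. If $p=2$, then either $\one$ is the only
simple object, or there are two simple objects and both have dimension 1. So $\C$ is
pointed.

Let $p$ be odd. Then $\C$ is integral \cite[Section 7]{Et}, so it is the category of
modules over a quasi-Hopf algebra $H$ of dimension $p$ \cite[Section 6.1]{EGNO}. Choose a
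basis of $H$ consisting of a basis of the radical and matrix units of a semisimple
complement. The coordinates of all structure maps and structure elements of $H$,
including the inverses of the associator and the antipode, generate a finitely generated
subring of $k$. Reduce modulo a maximal ideal of this ring and extend scalars to an
algebraic closure of the finite residue field. The span of the radical basis remains a
nilpotent ideal, and the matrix units remain matrix units. We thus obtain a quasi-Hopf
algebra of dimension $p$ over some $\overline{\mathbf F}_q$, whose simple modules have
the same dimensions as those of $H$. These dimensions are all 1 by Propositions
\ref{coprime} and \ref{defining}. Hence $\C$ is pointed.

The simple objects now form a group $\Gamma$, and $p=|\Gamma|\,\FP(P(\one))$. If
$|\Gamma|=p$, then $\C$ is semisimple and (a) holds. Otherwise $\Gamma$ is trivial. The
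dimension of $\C$ is then a power of the characteristic \cite[Section 2.2]{Et}, and (b)
holds. \qed

In characteristic 0, Theorem \ref{main} is the theorem of \cite{EGNO26}, which the
reduction above recovers.

\end{document}
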